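\documentclass[reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,tikz}
\usepackage[parfill]{parskip}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
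\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\title[Partition categories colored by objects]{Partition categories colored by objects\\ and a pre-Tannakian category\\ with no tensor functor to a semisimple one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results on the structure of pre-Tannakian categories over an algebraically closed field of characteristic zero. First, we construct a pre-Tannakian category with a short exact sequence which is not split by any tensor functor to a pre-Tannakian category. This category has no tensor functor to a semisimple category, and none to a strongly discrete (oligomorphic) category. Hence Deligne's theorem on fibre functors does not extend beyond moderate growth, even if all semisimple categories are allowed as targets. It also follows that tensor functors cannot always be amalgamated. Second, we prove an analogue of the Higman--Neumann--Neumann theorem: every countably generated pre-Tannakian category is a Serre tensor subcategory of a pre-Tannakian category generated by one simple object. In particular, finite generation does not pass to tensor subcategories. Both results come from categories of partition diagrams whose parts are colored by objects of a tensor category. We obtain a triangular decomposition of these categories from minimal cuts, and we show that it survives a family of quadratic relations.
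\end{abstract}

\maketitle

\section{Introduction}

Deligne~\cite{De90,De02} characterized the representation categories of affine groups and supergroups among all pre-Tannakian categories, that is, among abelian rigid symmetric monoidal categories with the usual finiteness properties. Let $\kk$ be an algebraically closed field of characteristic zero. By~\cite{De02}, a pre-Tannakian category over $\kk$ has a tensor functor to super vector spaces if and only if it has moderate growth, which means that the lengths of the tensor powers of each object grow at most exponentially.

The interpolation categories $\Rep(GL_t)$ and $\Rep(S_t)$ of~\cite{De07} do not have moderate growth. Many further examples were found by Knop~\cite{Kn}, and by Harman and Snowden~\cite{HS22}, who attached tensor categories to oligomorphic groups with a measure. Mazorchuk and Srivastava~\cite{MS} studied the category of partition diagrams whose parts are colored by a cyclic group. They proved that it has a triangular decomposition, that tensor products of its standard modules have standard filtrations, and that its Karoubi envelope is generically semisimple.

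The classification of all pre-Tannakian categories is posed in~\cite[Problem~1.1]{HS23}. Tannakian reconstruction suggests a way to approach it. A tensor functor $\cC\to\cE$ identifies $\cC$ with a category of representations of an affine group scheme in $\cE$, see~\cite[Th\'eor\`eme~8.17]{De90}. So one may hope that every $\cC$ has a tensor functor to a semisimple $\cE$, which would reduce the problem to semisimple categories and group schemes in them. This holds in moderate growth, and the non-semisimple abelian version of $\Rep(S_n)$ was constructed in~\cite{De07} as representations of such a group scheme. In characteristic $p$ it fails for the categories of~\cite{BEO}. The obstruction there is that the Frobenius functor is not exact, and it has no counterpart in characteristic zero, where every short exact sequence splits over some nonzero commutative ind-algebra~\cite[Section~7]{De90}.

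A second basic question concerns finiteness. A quotient of an affine group scheme of finite type has finite type, so a tensor subcategory of a finitely generated Tannakian category is finitely generated. Coulembier, Etingof and Ostrik~\cite[Section~4.3]{CEO} extended this to a larger class, and remarked that they knew no pre-Tannakian category for which it fails.

In this paper we show that both statements fail in general.

{\bf An extension which never splits.} In Theorem~\ref{thm:lock}, we construct a pre-Tannakian category $\cL$ over $\kk$ and a monomorphism $v:\one\to X$ in $\cL$ such that $F(v)$ is not split for any tensor functor $F$ from $\cL$ to a pre-Tannakian category. The reason is that $\cL$ has a second object $Z$ for which a retraction of $v$ would produce infinitely many linearly independent morphisms $\one\to Z$. In Corollary~\ref{cor:nofunctor}, we deduce that $\cL$ has no tensor functor to a semisimple category. To our knowledge, this is the first such example in characteristic zero.

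The same corollary excludes the strongly discrete categories, which are shown in~\cite{HS23} to come from oligomorphic groups. The working hypothesis of~\cite{HS23} is that algebraic-oligomorphic groups account for all pre-Tannakian categories over $\kk$. That hypothesis is not a precise statement. Our result rules out one natural precise form of it, in which the groups are affine group schemes in a strongly discrete category. In Corollary~\ref{cor:amalgam}, we also give two tensor functors out of $\Rep(GL_t)$ which do not become isomorphic in any pre-Tannakian category.

{\bf The embedding theorem.} Higman, Neumann and Neumann~\cite{HNN} proved that every countable group embeds into a group with two generators. In Theorem~\ref{thm:embedding}, we prove that a pre-Tannakian category is a tensor subcategory of a finitely generated one if and only if it is countably generated. The larger category can be generated by a simple object of any prescribed dimension.

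{\bf Partition diagrams colored by objects.} In Section~\ref{sec:diagrams}, we define categories of partition diagrams whose parts are colored by objects of an arbitrary pre-Tannakian category $\cC$. They are versions, relative to $\cC$, of the rigid categories freely generated by tensors, cf.~\cite{Me}. We give weights to the edges so that no part with an inner vertex can be divided into two halves of equal weight. Minimal cuts are then unique, and in Theorem~\ref{thm:td} they give a triangular decomposition. Its versions with two and three boundary pieces correspond to the decomposition in~\cite[Section~3.3]{MS} and to the analysis of tensor products in~\cite[Section~4.1]{MS}, which follow the framework of~\cite{BS,SS}. The uncrossing of cuts that we use is standard in combinatorial optimization, see~\cite{DJPSY}.

{\bf Passage to an abelian category.} In Theorem~\ref{thm:abelian}, we realize a category with such a decomposition inside a pre-Tannakian category, obtained as the heart of a $t$-structure. This method is due to Comes and Ostrik~\cite{CO} for $\Rep(S_n)$, and to Flake and Gruber~\cite{FG} for monoidal triangular categories. When $\cC$ is the category of vector spaces, Theorem~\ref{thm:abelian} is essentially a case of the monoidal Ringel duality of~\cite{FG}. We need a base $\cC$ which may be non-semisimple, so we give a complete proof. The main new step towards $\cL$ is Proposition~\ref{prop:relations}, which says that the triangular decomposition survives the relations that prevent $v$ from splitting.

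\section{Preliminaries}

In this section, we fix terminology and recall what we need about \'etale algebras and the gluing of $t$-structures. The field $\kk$ is algebraically closed of characteristic zero throughout.

\subsection{Pre-Tannakian categories}
A \emph{pre-Tannakian category} is an essentially small $\kk$-linear abelian category with a bilinear rigid symmetric monoidal structure, in which objects have finite length, morphism spaces are finite-dimensional and $\End(\one)=\kk$. Its tensor product is exact and $\one$ is simple. We regard a finite-dimensional vector space $V$ as the object $V\otimes\one$. A \emph{tensor functor} between pre-Tannakian categories is an exact $\kk$-linear symmetric monoidal functor. It is automatically faithful. For these facts see~\cite[Section~2]{De90}.

A \emph{tensor subcategory} is a full subcategory which contains $\one$ and is closed under direct sums, tensor products, duals and subquotients. A set of objects \emph{generates} the smallest tensor subcategory containing it. This defines \emph{finitely generated} and \emph{countably generated} categories.

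\subsection{\'Etale algebras}
A commutative algebra $A$ in a pre-Tannakian category is \emph{\'etale} if its trace form is nondegenerate, see~\cite[Section~4]{HS23}. Such an algebra is self-dual, and the inverse $e:\one\to A\otimes A$ of the trace form is a separability element. That is, the multiplication sends $e$ to $1$, and the two actions of $A$ on $e$ agree. A pre-Tannakian category is \emph{strongly discrete} if every object is a quotient of an \'etale algebra. By duality, every object then embeds into an \'etale algebra.

\begin{lemma}\label{lm:reduced}
If $A$ is \'etale, then the ring $\Hom(\one,A)$ has no nonzero nilpotent elements.
\end{lemma}

\begin{proof}
Let $\alpha^2=0$ and $I=\alpha A$. The morphism $(\alpha\otimes1)e=(1\otimes\alpha)e$ factors through $(I\otimes A)\cap(A\otimes I)=I\otimes I$. The multiplication sends this morphism to $\alpha$ and vanishes on $I\otimes I$. So $\alpha=0$.
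\end{proof}

\subsection{Gluing of \texorpdfstring{$t$}{t}-structures}
Let $j^*:\cD\to\cD''$ be a triangulated functor with kernel $\cD'$. Assume that $j^*$ has a fully faithful left adjoint $j_!$ and a right adjoint $j_*$, which is then also fully faithful. Every $P\in\cD$ lies in distinguished triangles
\begin{equation}\label{eq:triangles}
j_!j^*P\to P\to i^*P\to,\qquad i^!P\to P\to j_*j^*P\to,
\end{equation}
with $i^*P,\,i^!P\in\cD'$. The following result is contained in~\cite[Section~1.4]{BBD}.

\begin{theorem}\label{thm:glue}
Given $t$-structures on $\cD'$ and $\cD''$ with hearts $\cR'$ and $\cR''$, the formulas
\begin{align*}
\cD^{\le0}&=\{P\mid j^*P\in(\cD'')^{\le0},\ i^*P\in(\cD')^{\le0}\},\\
\cD^{\ge0}&=\{P\mid j^*P\in(\cD'')^{\ge0},\ i^!P\in(\cD')^{\ge0}\}
\end{align*}
define a $t$-structure on $\cD$. The inclusion of $\cD'$ and the functor $j^*$ are $t$-exact. The heart $\cR$ contains $\cR'$ as a Serre subcategory, and every object of $\cR$ has a largest subobject in $\cR'$ and a largest quotient in $\cR'$.
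\end{theorem}

\begin{lemma}\label{lm:length}
If all objects of $\cR'$ and $\cR''$ have finite length, then so do all objects of $\cR$.
\end{lemma}

\begin{proof}
Let $P_0,P_1,\ldots$ be a monotone chain of subobjects of $P$. After discarding finitely many terms, the chain $j^*P_i$ is constant. If the chain ascends, then all $P_i/P_0$ lie in the largest subobject of $P/P_0$ which belongs to $\cR'$. If it descends, then all $P_0/P_i$ are quotients of the largest quotient of $P_0$ which belongs to $\cR'$. In both cases the chain stabilizes.
\end{proof}

\section{Partition categories colored by objects}\label{sec:diagrams}

In this section, we define our diagram categories and prove their triangular decomposition. We fix a pre-Tannakian category $\cC$ and a parameter $t\in\kk$.

\subsection{Words and diagrams}
We use four labels $X,X^*,Z,Z^*$, with $X$ dual to $X^*$ and $Z$ dual to $Z^*$. The labels $X,X^*$ have \emph{weight} $2$, and the labels $Z,Z^*$ have weight $5$. A \emph{word} is a finite set $x$ of labelled points. Its weight $|x|$ is the sum of the weights of its points, and $x^*$ is obtained by dualizing all labels. We denote by $\Iso(x,y)$ the set of label preserving bijections from $x$ to $y$. The group $S_x=\Iso(x,x)$ is a product of four symmetric groups.

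\begin{definition}\label{def:signature}
A \emph{signature} over $\cC$ is a set of \emph{types}. Each type $\tau$ has $d(\tau)\ge1$ legs labelled $X$, at most one further leg, labelled $Z$ or $Z^*$, and a \emph{color} $Y_\tau\in\cC$. We require the following:
\begin{enumerate}
\item[(S1)] for each $d$, there are only finitely many types with $d(\tau)=d$;
\item[(S2)] $d(\tau)$ is even if and only if $\tau$ has a leg labelled $Z^*$.
\end{enumerate}
\end{definition}

Fix a signature. A \emph{diagram} on a word $x$ is a finite graph whose vertices are the points of $x$, each of degree one, and some \emph{inner vertices}. Each inner vertex has a type, and its half-edges are labelled like the legs of this type. Legs with equal labels are not ordered. An edge joins two points of $x$ with dual labels, or a point of $x$ and a leg with the same label, or two legs with dual labels. The weight of an edge is the weight of these labels. Diagrams are taken up to isomorphisms fixing $x$.

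No type has a leg labelled $X^*$, so every $X$-leg ends at a point of $x$. Consequently, the connected components of a diagram, which we call its \emph{parts}, induce a set-partition of $x$. There are three kinds of parts: a \emph{strand} has no inner vertex, a \emph{star} has one, and a \emph{barbell} has two, joined by an edge of weight $5$. By (S1), there are finitely many diagrams on $x$.

\begin{example}
The following diagram consists of a strand, a star and a barbell.
\begin{center}
\begin{tikzpicture}[pt/.style={circle,fill=black,inner sep=1.1pt},vx/.style={circle,draw,inner sep=1pt,minimum size=5mm}]
\foreach \i/\l in {1/X,2/X^*,3/X,4/X,5/X,6/X,7/X,8/X}
  \node[pt,label=above:{$\l$}] (p\i) at (\i,1) {};
\node[vx] (a) at (4,0) {$\tau_1$};
\node[vx] (b) at (6,0) {$\tau_2$};
\node[vx] (c) at (7.5,0) {$\tau_3$};
\draw (p1) to[bend right=70] (p2);
\draw (a)--(p3) (a)--(p4) (a)--(p5) (b)--(p6) (c)--(p7) (c)--(p8);
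\draw[very thick] (b)--(c);
\end{tikzpicture}
\end{center}
The thick edge joins the $Z$-leg of $\tau_2$ to the $Z^*$-leg of $\tau_3$.
\end{example}

For a diagram $D$, let $Y(D)\in\cC$ be the tensor product of the colors of its inner vertices. Since $\cC$ is symmetric, no order of the factors has to be chosen. Define
\[
H(x)=\bigoplus_{D\text{ on }x}Y(D),\qquad \cP(x,y)=H(x^*\sqcup y).
\]

{\bf Composition and the monoidal structure.} A diagram $D$ on $x^*\sqcup y$ and a diagram $D'$ on $y^*\sqcup z$ are glued along $y$. After deleting the closed loops, say $m$ of them, we obtain a diagram $D'\circ D$ on $x^*\sqcup z$ with the same inner vertices. The composition $\cP(y,z)\otimes\cP(x,y)\to\cP(x,z)$ is given on summands by $t^m$ times the canonical isomorphism $Y(D')\otimes Y(D)\to Y(D'\circ D)$. Disjoint union defines a tensor product, and strands define the identities, the symmetry and the duality. Thus $\cP$ is a word category in the following sense.

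\begin{definition}\label{def:td}
A \emph{word category} over $\cC$ is a symmetric monoidal category $\cP$ enriched in $\cC$, whose objects are the words, whose tensor product is disjoint union, and in which $x^*$ is dual to $x$. Bijections of words act through the symmetry. We write $H(x)=\cP(\varnothing,x)$.

A \emph{triangular decomposition} of $\cP$ consists of an enriched functor $\Phi_a:\cP\to\cC$ with a right action of $S_a$, for each word $a$, and of objects $N(a_1,\ldots,a_r)\in\cC$ with an action of $S_{a_1}\times\cdots\times S_{a_r}$, for $r=2,3$, subject to two conditions.
\begin{enumerate}
\item[(D1)] We have equivariant isomorphisms $\Phi_a(x)\cong\kk[\Iso(a,x)]$ whenever $|x|\le|a|$, and $N(a,b)\cong\kk[\Iso(a^*,b)]$ for all $a,b$.
\item[(D2)] For $r=2,3$, the enriched functor $(x_1,\ldots,x_r)\mapsto H(x_1\sqcup\cdots\sqcup x_r)$ has an exhaustive filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ by subfunctors, with natural isomorphisms
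\begin{equation}\label{eq:gr}
F_w/F_{w-1}\cong\bigoplus_{|a_1|+\cdots+|a_r|=w}
\big(\Phi_{a_1}(x_1)\otimes\cdots\otimes\Phi_{a_r}(x_r)\big)\otimes_{S_{a_1}\times\cdots\times S_{a_r}}N(a_1,\ldots,a_r).
\end{equation}
Here each $a_i$ runs over representatives of the isomorphism classes of words.
\end{enumerate}
\end{definition}

\subsection{Minimal cuts}
Let $D$ be a diagram on $x$. For a set $A$ of vertices of $D$, let $c(A)$ be the total weight of the edges with exactly one end in $A$. Checking one edge at a time gives
\begin{align}
c(A\cap B)+c(A\cup B)&\le c(A)+c(B),\label{eq:sub}\\
c(A\setminus B)+c(B\setminus A)&\le c(A)+c(B).\label{eq:posi}
\end{align}
For $y\subset x$, a \emph{$y$-cut} is a set $A$ of vertices with $A\cap x=y$, and its weight is $c(A)$. Let $\kappa_y(D)$ be the least weight of a $y$-cut. A $y$-cut of this weight is called \emph{minimal}. We have $\kappa_y(D)\le c(y)\le|y|$, and we call $D$ \emph{reduced at $y$} if $\kappa_y(D)=|y|$. In that case no strand has both ends in $y$. Since $\kappa_y$ is additive over parts, $D$ is reduced at $y$ if and only if each part is reduced at its intersection with $y$.

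\begin{lemma}\label{lm:unique}
Let $D$ be a diagram on $x$.
\begin{enumerate}[$($a$)$]
\item If $K$ is a nonempty connected set of inner vertices, then the edges leaving $K$ cannot be divided into two classes of equal total weight.
\item For each $y\subset x$, the minimal $y$-cut is unique.
\item The minimal cuts of two disjoint subsets of $x$ are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K$ is one vertex with a leg labelled $Z$ or $Z^*$, then the edges leaving $K$ have odd total weight. In the other cases they all have weight $2$, and their number is odd by (S2). This proves (a).

By \eqref{eq:sub}, the intersection and the union of two minimal $y$-cuts are minimal. So, if (b) fails, there are minimal $y$-cuts $A\subsetneq B$. The difference $c(B)-c(A)=0$ is the sum of the nonnegative numbers $c(A\cup K)-c(A)$, taken over the connected components $K$ of $B\setminus A$. Hence these numbers vanish. This means that the edges from $K$ to $A$ carry exactly half of the weight leaving $K$, contrary to (a).

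Let $A$ and $B$ be the minimal cuts of disjoint subsets $y$ and $z$. Then $A\setminus B$ is a $y$-cut and $B\setminus A$ is a $z$-cut. By \eqref{eq:posi} both are minimal, so $A\setminus B=A$ by (b).
\end{proof}

Let $x=x_1\sqcup\cdots\sqcup x_r$. By a \emph{reduced tuple} we mean words $a_1,\ldots,a_r$, diagrams $U_i$ on $a_i^*\sqcup x_i$ which are reduced at $a_i^*$, and a diagram $D_0$ on $a_1\sqcup\cdots\sqcup a_r$ which is reduced at every $a_i$.

\begin{lemma}\label{lm:factor}
Every diagram $D$ on $x$ is the composite $(U_1\sqcup\cdots\sqcup U_r)\circ D_0$ of a reduced tuple. This tuple is unique up to isomorphisms of the words $a_i$. No loops occur in the composition, and $|a_i|=\kappa_{x_i}(D)$.
\end{lemma}

\begin{proof}
Let $A_i$ be the minimal $x_i$-cut of $D$. These sets are disjoint. Sever the edges leaving $A_i$, and let $a_i$ be the word formed by the points of severance. Then $A_i$ gives a diagram $U_i$, and what remains is a diagram $D_0$. An edge from $A_i$ to $A_j$ is severed twice and leaves a strand in $D_0$. The complements of the $a_i^*$-cuts of $U_i$ are the $x_i$-cuts of $D$ contained in $A_i$. The $a_i$-cuts of $D_0$ correspond to the $x_i$-cuts of $D$ which contain $A_i$ and avoid the other $A_j$. Both correspondences preserve weights, so the tuple is reduced.

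Conversely, let $D$ be the composite of a reduced tuple, and let $B_i$ consist of $x_i$ and the inner vertices of $U_i$. No strand of $U_i$ or $D_0$ has both ends on $a_i$. So there are no loops, and the edges of $D$ leaving $B_i$ correspond bijectively to the points of $a_i$. It remains to prove that $B_i=A_i$.

The correspondences above show that $c(B)\ge c(B_i)$ for every $x_i$-cut $B$ which is contained in $B_i$, and for every $x_i$-cut $B$ which contains $B_i$ and avoids the other $B_j$. For $j\neq i$, we therefore have $c(B_j\setminus A_i)\ge c(B_j)$. By \eqref{eq:posi}, this gives $c(A_i\setminus B_j)\le c(A_i)$, so $A_i$ avoids $B_j$ by uniqueness. Now \eqref{eq:sub} gives
\[
c(A_i)\ge c(A_i\cap B_i)+c(A_i\cup B_i)-c(B_i)\ge c(B_i).
\]
Hence $B_i$ is minimal, and $B_i=A_i$.
\end{proof}

\subsection{The triangular decomposition}
For $y\subset x$, let $H_{<y}(x)\subset H(x)$ be the sum of the images of the composition maps
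\[
\cP(b,y)\otimes H\big(b\sqcup(x\setminus y)\big)\to H(x),\qquad |b|<|y|.
\]
In such a composite, $y$ and the inner vertices of the first factor form a $y$-cut of weight at most $|b|$. Conversely, a diagram which is not reduced at $y$ can be severed along its minimal $y$-cut. So $H_{<y}(x)$ is the sum of the $Y(D)$ for which $D$ is not reduced at $y$. For disjoint subsets $y_1,\ldots,y_s$ of $x$, we get
\begin{equation}\label{eq:quot}
H(x;y_1,\ldots,y_s):=H(x)\Big/\sum_{i=1}^sH_{<y_i}(x)\ \cong\bigoplus_{D\text{ reduced at all }y_i}Y(D).
\end{equation}

\begin{theorem}[Triangular decomposition]\label{thm:td}
The word category of any signature has a triangular decomposition with
\[
\Phi_a(x)=H(a^*\sqcup x;a^*),\qquad N(a_1,\ldots,a_r)=H(a_1\sqcup\cdots\sqcup a_r;a_1,\ldots,a_r).
\]
The subfunctor $F_w$ is the sum of the images of the composition maps
\begin{equation}\label{eq:comp}
\cP(a_1,x_1)\otimes\cdots\otimes\cP(a_r,x_r)\otimes H(a_1\sqcup\cdots\sqcup a_r)\to H(x_1\sqcup\cdots\sqcup x_r)
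\end{equation}
with $\sum_i|a_i|\le w$, and these maps induce the isomorphism \eqref{eq:gr}.
\end{theorem}

\begin{proof}
Let $D$ be a diagram on $a^*\sqcup x$ which is reduced at $a^*$, and let $B$ be one of its parts. The cut of $B$ containing all its inner vertices shows that $|B\cap a^*|\le|B\cap x|$. If $|x|\le|a|$, then equality holds for all parts. By Lemma~\ref{lm:unique}(a), every part is then a strand from $a^*$ to $x$, so $D$ is given by an element of $\Iso(a,x)$. Such diagrams are reduced on both sides. This proves both statements in (D1).

If $\sum_i|a_i|=w$, then \eqref{eq:comp} takes values in $F_{w-1}$ as soon as one of its factors is restricted to a subobject $H_{<a_i^*}$ or $H_{<a_i}$. So composition induces a natural map from the right hand side of \eqref{eq:gr} to $F_w/F_{w-1}$.

A diagram in the image of \eqref{eq:comp} satisfies $\kappa_{x_i}\le|a_i|$. Together with Lemma~\ref{lm:factor}, this shows that $F_w/F_{w-1}$ is the sum of the $Y(D)$ with $\sum_i\kappa_{x_i}(D)=w$. By \eqref{eq:quot}, before taking coinvariants, the right hand side of \eqref{eq:gr} is a direct sum indexed by reduced tuples. The summand of a tuple maps isomorphically onto $Y(D)$, where $D$ is its composite. By Lemma~\ref{lm:factor}, the tuples with a given composite form exactly one orbit of $S_{a_1}\times\cdots\times S_{a_r}$. Hence the induced map on coinvariants is an isomorphism.
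\end{proof}

\section{The associated pre-Tannakian category}\label{sec:abelian}

In this section, $\cP$ is any word category over $\cC$ with a triangular decomposition. We construct a pre-Tannakian category which contains $\cC$ and the words.

\subsection{The additive category}
Consider formal products $M\otimes x$, where $M\in\cC$ and $x$ is a word, with
\[
\Hom(M\otimes x,M'\otimes y)=\Hom_\cC\big(M,M'\otimes\cP(x,y)\big).
\]
They form a $\kk$-linear rigid symmetric monoidal category.

Let $\Lambda$ be the set of isomorphism classes of pairs $\lambda=(a,\rho)$, where $a$ is a word and $\rho$ is an irreducible representation of $S_a$. Put $|\lambda|=|a|$ and $\lambda^*=(a^*,\rho)$. Choose a primitive idempotent $e_\lambda\in\kk[S_a]$ corresponding to $\rho$, and let $T_\lambda$ be its image on $a$ in the additive Karoubi envelope. Since $\rho$ is self-dual, $T_\lambda^*\cong T_{\lambda^*}$. Let $\cT$ be the full subcategory of this envelope formed by the finite direct sums of objects $M\otimes T_\lambda$. It contains all words and is closed under tensor products and duals.

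The monoidal functor $\cC\to\cT$ given by $M\mapsto M\otimes\varnothing$ has a right adjoint $\Gamma$, given by $\Gamma(M\otimes x)=M\otimes H(x)$. In the same way, $\Phi_a$ extends to an additive functor $\cT\to\cC$, and we put $\Phi_\lambda=\Phi_ae_\lambda$. Decomposing the coinvariants in \eqref{eq:gr} according to irreducible representations, we obtain the following from (D1) and (D2).
\begin{enumerate}
\item[(T1)] We have $\Phi_\lambda(T_\lambda)\cong\one$, and $\Phi_\lambda(M\otimes T_\mu)=0$ if $\mu\ne\lambda$ and $|\mu|\le|\lambda|$.
\item[(T2)] The functor $\Gamma(P\otimes Q)$ has a natural filtration with factors $\Phi_{\lambda^*}(P)\otimes\Phi_\lambda(Q)$, one for each $\lambda\in\Lambda$.
\item[(T3)] The functor $\Gamma(P\otimes Q\otimes R)$ has a natural filtration with factors $\Phi_\lambda(P)\otimes\Phi_\mu(Q)\otimes\Phi_\nu(R)\otimes N_{\lambda\mu\nu}$, one for each triple in $\Lambda$, where $N_{\lambda\mu\nu}\in\cC$.
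\end{enumerate}
There are finitely many elements of $\Lambda$ of each weight. So, by (T1), these filtrations are finite for fixed arguments. By naturality, (T2) and (T3) also hold for bounded complexes. We enumerate $\Lambda$ as $\lambda_0,\lambda_1,\ldots$ in order of weakly increasing weight. Note that $T_{\lambda_0}=\one$.

\subsection{Standard and costandard complexes}
Let $\cN\subset K^b(\cT)$ consist of the complexes $P$ such that $\Gamma(Q\otimes P)$ is acyclic for all $Q\in K^b(\cT)$. This is a thick tensor ideal. It is closed under duals, since $P^*$ is a summand of $P^*\otimes P\otimes P^*$. So the Verdier quotient
\[
\cD=K^b(\cT)/\cN
\]
is a rigid symmetric monoidal triangulated category.

For $M\in K^b(\cC)$, we have $\Gamma(M\otimes P)=M\otimes\Gamma(P)$. Hence acyclic complexes over $\cC$ lie in $\cN$. Also, $\Gamma$ sends $\cN$ to acyclic complexes. Therefore both adjoint functors, with their unit and counit, descend to the quotients. By rigidity, we get
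\begin{equation}\label{eq:adj}
\Hom_\cD(M\otimes P,Q)\cong\Hom_{D^b(\cC)}\big(M,\Gamma(P^*\otimes Q)\big).
\end{equation}
The unit of this adjunction is $\id_M\otimes\eta_P$, where $\eta_P:\one\to\Gamma(P^*\otimes P)$ corresponds to $\id_P$.

\begin{lemma}\label{lm:nabla}
There are complexes $\nabla_\lambda\in K^b(\cT)$, for $\lambda\in\Lambda$, with the following properties, in which $\Delta_\lambda=(\nabla_{\lambda^*})^*$ and $\Psi_\lambda=\Gamma(\nabla_{\lambda^*}\otimes-):\cD\to D^b(\cC)$.
\begin{enumerate}[$($a$)$]
\item As a graded object, $\nabla_\lambda$ is the direct sum of $T_\lambda$, placed in degree zero, and of shifts of objects $M\otimes T_\mu$ with $|\mu|<|\lambda|$.
\item We have $\Phi_\lambda(\nabla_\lambda)\cong\one$, and $\Phi_\mu(\nabla_\lambda)$ is acyclic for $\mu\ne\lambda$.
\item For every $P\in K^b(\cT)$, we have $\Psi_\lambda(P)\cong\Phi_\lambda(P)$ in $D^b(\cC)$.
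\item The left adjoint $M\mapsto M\otimes\Delta_\lambda$ of $\Psi_\lambda$ is fully faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that (a) and (b) for $\lambda^*$ imply (c) and (d) for $\lambda$. In the filtration (T2) of $\Gamma(\nabla_{\lambda^*}\otimes P)$, one factor is $\Phi_\lambda(P)$ and the others are acyclic. This gives (c). The complex $\Delta_\lambda$ also has the form described in (a). So, by (c) and (T1),
\[
\Gamma(\Delta_\lambda^*\otimes\Delta_\lambda)\cong\Phi_\lambda(\Delta_\lambda)\cong\one.
\]
In particular, $\Delta_\lambda\ne0$ in $\cD$. Thus $\eta_{\Delta_\lambda}$ is nonzero, hence invertible, and (d) follows.

We now construct $\nabla_\lambda$ by induction on $|\lambda|$. Start with $P=T_\lambda$, and go backwards through our list of those $\mu$ for which $|\mu|<|\lambda|$. At the step $\mu$, replace $P$ by the cone of the counit
\[
\Gamma(\Delta_\mu^*\otimes P)\otimes\Delta_\mu\to P,
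\]
taken in $K^b(\cT)$. By (d) for $\mu$, the functor $\Psi_\mu$ vanishes on this cone. So $\Phi_\mu(P)$ becomes acyclic, by (c). The terms added to $P$ have the form $M\otimes T_\nu$ with $\nu=\mu$ or $|\nu|<|\mu|$. By (T1), they do not change $\Phi_{\mu'}(P)$ for any $\mu'$ which comes after $\mu$ in the list. Hence the final complex satisfies (a) and (b).
\end{proof}

\subsection{The heart}

\begin{theorem}\label{thm:abelian}
There are a pre-Tannakian category $\cR(\cP)$ and a fully faithful $\kk$-linear symmetric monoidal functor $\cT\to\cR(\cP)$ with the following properties.
\begin{enumerate}[$($a$)$]
\item The induced functor $\cC\to\cR(\cP)$ is an equivalence onto a Serre tensor subcategory.
\item Every object of $\cR(\cP)$ is a subquotient of an object of $\cT$.
\item If $H(X)=H(X^*)=0$, then $X$ is simple in $\cR(\cP)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $n\ge-1$, let $\cD_n\subset\cD$ be the common kernel of the functors $\Psi_{\lambda_j}$ with $j>n$. By Lemma~\ref{lm:nabla}(c), property (T2) gives $\cD_{-1}=0$, and (T1) gives $\cD=\bigcup_n\cD_n$. Also by (T1), the category $\cD_n$ contains $M\otimes\Delta_{\lambda_j}$ and $M\otimes\nabla_{\lambda_j}$ for $j\le n$ and $M\in D^b(\cC)$. Lemma~\ref{lm:nabla} further gives, naturally in $M$,
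\begin{equation}\label{eq:orth}
\Psi_\lambda(M\otimes\nabla_\lambda)\cong M,\qquad \Psi_\mu(M\otimes\nabla_\lambda)=0\quad\text{for }\mu\ne\lambda.
\end{equation}

{\em The $t$-structure.} Let $\lambda=\lambda_n$, and let $j^*:\cD_n\to D^b(\cC)$ be the restriction of $\Psi_\lambda$. Its kernel is $\cD_{n-1}$, and it has the fully faithful left adjoint $j_!=-\otimes\Delta_\lambda$. The cone of $j_!j^*P\to P$ lies in $\cD_{n-1}$. By induction, $\cD_n$ is therefore generated, as a triangulated category, by the objects $M\otimes\Delta_{\lambda_j}$ with $j\le n$. By \eqref{eq:adj} and \eqref{eq:orth}, it follows that $\Hom_\cD(\cD_{n-1},M\otimes\nabla_\lambda)=0$. So, for $P\in\cD_n$,
\[
\Hom_\cD(P,M\otimes\nabla_\lambda)\cong\Hom_\cD(j_!j^*P,M\otimes\nabla_\lambda)\cong\Hom_{D^b(\cC)}(j^*P,M).
\]
Thus $j_*=-\otimes\nabla_\lambda$ is right adjoint to $j^*$.

We apply Theorem~\ref{thm:glue} successively, each time with the standard $t$-structure on $D^b(\cC)$. This gives compatible $t$-structures on all $\cD_n$, and hence one on $\cD$. Let $\cR_n$ and $\cR=\cR(\cP)=\bigcup_n\cR_n$ be the hearts. Each $\cR_n$ is a Serre subcategory of $\cR$, and all objects have finite length by Lemma~\ref{lm:length}. Since $\Delta_{\lambda_0}=\one$, the functor $\cC\to\cR_0$ is an equivalence.

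Induction on $n$, using \eqref{eq:triangles} and \eqref{eq:orth}, gives three descriptions:
\begin{enumerate}[(i)]
\item $\cD^{\le0}$ is the closure under extensions of the objects $M\otimes\Delta_\lambda$ with $M\in D^{\le0}(\cC)$;
\item $\cD^{\ge0}$ is the closure under extensions of the objects $M\otimes\nabla_\lambda$ with $M\in D^{\ge0}(\cC)$;
\item $P\in\cD^{\ge0}$ if and only if $\Psi_\lambda(P)\in D^{\ge0}(\cC)$ for all $\lambda$.
\end{enumerate}
For (iii), note that $\Psi_{\lambda_j}(i^!P)\cong\Psi_{\lambda_j}(P)$ when $P\in\cD_n$ and $j<n$.

{\em The monoidal structure.} By (i) and (ii), duality exchanges $\cD^{\le0}$ and $\cD^{\ge0}$. Let $P,Q\in\cD^{\ge0}$. By (iii) and Lemma~\ref{lm:nabla}, every factor of the filtration (T3) of
\[
\Psi_\lambda(P\otimes Q)=\Gamma(\nabla_{\lambda^*}\otimes P\otimes Q)
\]
is a tensor product of objects of $D^{\ge0}(\cC)$. The tensor product of $\cC$ is exact, so $P\otimes Q\in\cD^{\ge0}$. By duality, $\cD^{\le0}$ is closed under tensor products as well. Hence $\cR$ is closed under tensor products and duals. By (iii), the objects of $\cT$ and their duals lie in $\cD^{\ge0}$, so they lie in $\cR$.

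For $P,Q\in\cR$, the complex $\Gamma(P^*\otimes Q)=\Psi_{\lambda_0}(P^*\otimes Q)$ lies in $D^{\ge0}(\cC)$. So \eqref{eq:adj} gives
\[
\Hom_\cR(P,Q)\cong\Hom_\cC\big(\one,\mathrm H^0\Gamma(P^*\otimes Q)\big).
\]
This space is finite-dimensional, and it equals $\Hom_\cT(P,Q)$ when $P,Q\in\cT$. We conclude that $\cR$ is pre-Tannakian, that $\cT\to\cR$ is fully faithful, and that (a) holds.

{\em The remaining claims.} Represent $P\in\cR$ by a complex $P^\bullet$ over $\cT$, and let $P'$ be its subcomplex of terms of nonnegative degree. The cone of $P'\to P$ lies in $\cD^{\le-1}$, and the fibre of $P'\to P^0$ lies in $\cD^{\ge1}$. So the zeroth cohomology of $P'$ in $\cR$ surjects onto $P$ and embeds into $P^0$. This proves (b).

Let $X=T_{\lambda_n}$. The empty word is the only word of smaller weight. Under the assumption of (c), the construction in Lemma~\ref{lm:nabla} therefore gives $\nabla_{\lambda_n}=X=\Delta_{\lambda_n}$. Thus $X=j_*\one=j_!\one$ has no nonzero subobject or quotient in $\cR_{n-1}$. Since $j^*$ is exact and $j^*X\cong\one$ is simple, $X$ is simple.
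\end{proof}

\section{The embedding theorem}

In this section, we apply the construction to a signature whose colors generate $\cC$.

\begin{theorem}\label{thm:embedding}
For a pre-Tannakian category $\cC$ over $\kk$, the following are equivalent.
\begin{enumerate}[$($a$)$]
\item $\cC$ is countably generated.
\item For every $t\in\kk$, the category $\cC$ is equivalent to a Serre tensor subcategory of a pre-Tannakian category generated by one simple object of dimension $t$.
\item $\cC$ is equivalent to a tensor subcategory of a finitely generated pre-Tannakian category.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (a), and let $Y_3,Y_5,Y_7,\ldots$ generate $\cC$. For each odd $d\ge3$, take one type with $d$ legs labelled $X$, no further leg, and color $Y_d$. Let $\cP$ be the word category of this signature. By Theorems~\ref{thm:td} and~\ref{thm:abelian}, $\cC$ is a Serre tensor subcategory of $\cR(\cP)$. There is no diagram on a single point, so $X$ is simple. Its dimension is $t$.

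The star on $d$ points gives a direct summand $Y_d$ of $\Gamma(X^{\otimes d})$. Its inclusion corresponds to a morphism $Y_d\to X^{\otimes d}$. The kernel $K$ of this morphism in $\cR(\cP)$ lies in $\cC$. By full faithfulness and adjunction, the composite $K\to Y_d\to\Gamma(X^{\otimes d})$ is zero, so $K=0$. Thus every $Y_d$ is a subobject of a tensor power of $X$, and the tensor subcategory generated by $X$ contains $\cC$. This proves (b), which clearly implies (c).

Assume that $\cC$ lies in a category generated by an object $W$. Let $\cE_n$ be the category of subquotients of direct sums of copies of $(\one\oplus W\oplus W^*)^{\otimes n}$. Every object lies in some $\cE_n$. By~\cite[Proposition~2.14]{De90}, $\cE_n$ is equivalent to the category of finite-dimensional modules over a finite-dimensional algebra $R_n$. Since $\cC$ is closed under direct sums and subobjects, the regular module $R_n$ has a largest quotient $Q_n$ in $\cC$. Every object of $\cC\cap\cE_n$ is a sum of cyclic submodules, hence a quotient of a sum of copies of $Q_n$. So the objects $Q_n$ generate $\cC$.
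\end{proof}

\begin{corollary}
A finitely generated pre-Tannakian category over $\kk$ can have tensor subcategories which are not finitely generated. Over $\mathbb C$, the dimensions of its objects can generate a field of infinite transcendence degree over $\mathbb Q$.
\end{corollary}

\begin{proof}
For the first claim, apply Theorem~\ref{thm:embedding} to finite-dimensional $\mathbb Q$-graded vector spaces. For the second, apply it to the union of the semisimple categories $\Rep(GL_{t_1})\boxtimes\cdots\boxtimes\Rep(GL_{t_n})$, where $t_1,t_2,\ldots$ are algebraically independent.
\end{proof}

\section{An extension which no tensor functor splits}

In this section, we impose relations on a word category over vector spaces and show that it keeps its triangular decomposition. We then study the tensor functors out of the associated pre-Tannakian category.

\subsection{Generators and relations}
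Consider the following types, all with color $\kk$, where $m,n\ge1$:
\begin{itemize}
\item $v$, with one $X$-leg;
\item $f_m$, with $2m+1$ legs labelled $X$ and one leg labelled $Z$;
\item $g_n$, with $2n$ legs labelled $X$ and one leg labelled $Z^*$.
\end{itemize}
Let $B$ be a word of $2m+2n+1$ points labelled $X$. For a subset $J\subset B$ with $2m+1$ points, let $h_{mn}(J)$ be the barbell in which $f_m$ is attached to $J$ and $g_n$ is attached to $B\setminus J$. Let $v^B$ be the diagram with a vertex $v$ at every point of $B$. The element
\begin{equation}\label{eq:relation}
\rho_{mn}=\sum_Jh_{mn}(J)-\delta_{mn}\,v^B
\end{equation}
is invariant under $S_B$. We denote by $\overline\cP$ the quotient of the word category of this signature by the tensor ideal generated by all $\rho_{mn}$.

{\bf The Koszul complex.} To study $\overline\cP$, we work over the pre-Tannakian category of finite-dimensional $\ZZ$-graded vector spaces with the Koszul sign rule. We place the colors of $v,f_m,g_n$ in degree zero. For all $m,n\ge1$, we add a type $r_{mn}$ with $2m+2n+1$ legs labelled $X$, whose color is $\kk$ in homological degree one. Conditions (S1) and (S2) hold. From now on, $\cP$ and $H$ refer to this larger signature.

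Let $\partial$ be the odd derivation which replaces a vertex $r_{mn}$ by $\rho_{mn}$. Since $\rho_{mn}$ contains no vertex of degree one, $\partial^2=0$. The replacement is local, so composition and tensor product in $\cP$ are chain maps. The zeroth homology of $\cP$ is $\overline\cP$. Each $H_{<y}(x)$ is a sum of images of chain maps, so the quotients \eqref{eq:quot} are complexes.

The next lemma is the reason for our choice of weights.

\begin{lemma}\label{lm:koszul}
Each complex $H(x;y_1,\ldots,y_s)$ has homology only in degree zero.
\end{lemma}

\begin{proof}
In this proof, reduced means reduced at every $y_i$. The complex has a basis of reduced diagrams, and the terms of $\partial$ which are not reduced are discarded. Write $\partial=\partial_0+\partial_1$ according to the two terms in \eqref{eq:relation}. The map $\partial_0$ preserves the set-partition of $x$ induced by a diagram, while $\partial_1$ increases the number of parts. Filtering by the number of parts, we see that it suffices to prove the claim for $\partial_0$.

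Being reduced is a condition on each part separately. So, with respect to $\partial_0$, our complex is the direct sum, over all set-partitions of $x$, of the tensor products of the complexes $K(B)$ of their blocks. Here $K(B)$ is spanned by the connected reduced diagrams on $B$, and it lies in degrees one and zero. It is enough to prove that its differential is injective.

The degree one part of $K(B)$ is spanned by reduced stars $r_{mn}$. Such a star is sent to the sum of the reduced barbells $h_{mn}(J)$, and different pairs $(m,n)$ give different barbells. So we have to show the following: \emph{if the star $r_{mn}$ on $B$ is reduced, then some $h_{mn}(J)$ is reduced.}

Put $d=2m+1$, $d'=2n$ and $\ell=d+d'$. Let $y_0$ be the complement of $y_1\sqcup\cdots\sqcup y_s$ in $x$, and let $p_i$ be the number of points of $B\cap y_i$. As the star is reduced, $p_i\le \ell/2$ for $i\ge1$. The numbers $p_id/\ell$, for $0\le i\le s$, have sum $d$. Round each of them up or down to an integer $j_i$ so that the sum is still $d$. Choose $J\subset B$ with exactly $j_i$ points in $y_i$. For $i\ge1$, we then have
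\[
j_i<\frac d2+1,\qquad p_i-j_i<\frac{d'}2+1.
\]
The barbell $h_{mn}(J)$ has four cuts for $B\cap y_i$. According to whether the cut contains no inner vertex, only $f_m$, only $g_n$, or both, its weight is
\[
2p_i,\qquad 2p_i+(2d+5-4j_i),\qquad 2p_i+\big(2d'+5-4(p_i-j_i)\big),\qquad 2(\ell-p_i).
\]
All four numbers are at least $2p_i$. Hence $h_{mn}(J)$ is reduced.
\end{proof}

\begin{proposition}\label{prop:relations}
The word category $\overline\cP$ has a triangular decomposition.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:td} to $\cP$. The subfunctors $F_w$ and the isomorphisms \eqref{eq:gr} are defined by composition, so they respect $\partial$. By Lemma~\ref{lm:koszul}, the complexes $\Phi_a(x)$ and $N(a_1,\ldots,a_r)$ have homology only in degree zero. Tensor products and coinvariants of finite groups are exact. So $F_w/F_{w-1}$ also has homology only in degree zero, and this homology is given by \eqref{eq:gr} with $\Phi_a$ and $N$ replaced by $\mathrm H_0(\Phi_a)$ and $\mathrm H_0(N)$. In particular, the sequences
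\[
0\to \mathrm H_0(F_{w-1})\to \mathrm H_0(F_w)\to \mathrm H_0(F_w/F_{w-1})\to0
\]
are exact. Thus the functors $\mathrm H_0(F_w)$ give the filtration required in (D2) for $\overline\cP$. The complexes appearing in (D1) are spanned by diagrams without inner vertices, so they equal their zeroth homology.
\end{proof}

\subsection{The main theorem}
Let $\cL=\cR(\overline\cP)$ be the pre-Tannakian category given by Proposition~\ref{prop:relations} and Theorem~\ref{thm:abelian}. It is generated by $X$ and $Z$, and $\dim X=t$. The stars define morphisms
\[
v:\one\to X,\qquad f_m:\one\to Z\otimes X^{\otimes(2m+1)},\qquad g_n:\one\to Z^*\otimes X^{\otimes2n},
\]
which satisfy the relations $\rho_{mn}=0$. The only diagram on the word $X$ is the star $v$, and it has degree zero. Hence $v\ne0$ in $\cL$. Since $\one$ is simple, $v$ is a monomorphism.

\begin{theorem}\label{thm:lock}
Let $F:\cL\to\cE$ be a tensor functor to a pre-Tannakian category. For every commutative algebra $A$ in $\cE$ and every morphism $u:F(X)\to A$, the element $u\circ F(v)$ of the ring $\Hom(\one,A)$ is nilpotent. In particular, the image under $F$ of the exact sequence
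\[
0\to\one\xrightarrow{\ v\ }X\to X/\one\to0
\]
is not split.
\end{theorem}

\begin{proof}
Put $\alpha=u\circ F(v)$. Let $u_d:F(X)^{\otimes d}\to A$ be $u^{\otimes d}$ followed by the multiplication, and define
\[
\bar f_m=(\id\otimes u_{2m+1})\circ F(f_m):\one\to F(Z)\otimes A,\qquad
\bar g_n=(\id\otimes u_{2n})\circ F(g_n):\one\to F(Z)^*\otimes A.
\]
The evaluation of $F(Z)$ and the multiplication of $A$ give a $\kk$-bilinear pairing
\[
\langle-,-\rangle:\Hom(\one,F(Z)\otimes A)\times\Hom(\one,F(Z)^*\otimes A)\to\Hom(\one,A).
\]
Let $\ell=2m+2n+1$. Since $A$ is commutative, we have $u_\ell\circ F(h_{mn}(J))=\langle\bar f_m,\bar g_n\rangle$ for every $J$. So the relation $\rho_{mn}=0$ gives
\[
\binom{\ell}{2n}\langle\bar f_m,\bar g_n\rangle=\delta_{mn}\,\alpha^\ell.
\]
If $\alpha$ is not nilpotent, then $\bar f_1,\bar f_2,\ldots$ are linearly independent. This is impossible, as $\Hom(\one,F(Z)\otimes A)$ is finite-dimensional. For the last claim, take $A=\one$. A retraction $u$ of $F(v)$ would give $\alpha=1$.
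\end{proof}

\subsection{Applications: fibre functors and amalgamation}

\begin{corollary}\label{cor:nofunctor}
The category $\cL$ has no tensor functor to a semisimple pre-Tannakian category, and none to a strongly discrete one. Moreover, every countably generated pre-Tannakian category $\cC$ is a tensor subcategory of a pre-Tannakian category which is generated by one simple object and has the same two properties.
\end{corollary}

\begin{proof}
For a tensor functor $F:\cL\to\cE$, the morphism $F(v)$ is a monomorphism. If $\cE$ is semisimple, then it splits, contrary to Theorem~\ref{thm:lock}. If $\cE$ is strongly discrete, choose a monomorphism $u$ from $F(X)$ to an \'etale algebra. Then $u\circ F(v)$ is nonzero, and it is nilpotent by Theorem~\ref{thm:lock}. This contradicts Lemma~\ref{lm:reduced}. For the last claim, apply Theorem~\ref{thm:embedding} to the Deligne product $\cC\boxtimes\cL$, which is pre-Tannakian by~\cite[Section~5]{De90}.
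\end{proof}

For $t\notin\ZZ$, the categories $\Rep(GL_t)$ and $\Rep(S_t)$ are semisimple, and each object of dimension $t$ in a pre-Tannakian category is the image of the generating object of $\Rep(GL_t)$ under a tensor functor, see~\cite{De07}. Let $F_1:\Rep(GL_t)\to\cL$ correspond to $X$, and let $F_2:\Rep(GL_t)\to\Rep(S_t)$ correspond to the permutation object.

\begin{corollary}\label{cor:amalgam}
There is no pre-Tannakian category $\cE$ with tensor functors $G_1:\cL\to\cE$ and $G_2:\Rep(S_t)\to\cE$ such that $G_1F_1\cong G_2F_2$.
\end{corollary}

\begin{proof}
The permutation object is an \'etale algebra. So we would get an isomorphism $u$ from $G_1(X)$ to an \'etale algebra in $\cE$. As above, $u\circ G_1(v)$ would be nonzero and nilpotent, contrary to Lemma~\ref{lm:reduced}.
\end{proof}

\begin{remark}
We point out two limits of these results.
\begin{enumerate}
\item In~\cite{HS23}, a pre-Tannakian category is called discrete if every object is a subquotient of an \'etale algebra. Our argument does not decide whether $\cL$ has a tensor functor to a discrete category which is not strongly discrete.
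\item The construction uses the semisimplicity of the algebras $\kk[S_a]$. We do not know whether Theorem~\ref{thm:embedding} holds in positive characteristic.
\end{enumerate}
\end{remark}

\end{document}
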